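\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\U{{\mathcal U}}
\def\K{{\mathcal K}}
\def\G{{\mathcal G}}
\def\PP{{\mathcal P}}
\def\JS{{\mathcal Z}}
\def\CQ{{\mathcal C}_{\Q}}

\newcommand{\dn}{\operatorname{dim_{nuc}}}
\newcommand{\dr}{\operatorname{dr}}
\newcommand{\Prim}{\operatorname{Prim}}

\numberwithin{equation}{section}

\begin{document}

\title[Extensions and Hecke $C^*$-algebras]{\boldmath{Nuclear dimension of extensions and of Hecke $C^*$-algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

In \cite{BLPR}, Brownlowe, Larsen, Putnam and Raeburn took apart the Hecke $C^*$-algebra $\CQ$ of Bost and Connes \cite{BC}. This algebra is the closed union of subalgebras $A_F$, one for each finite set $F$ of primes. They found in $A_F$ a composition series with an AF ideal at the bottom, $C(\T^F)$ at the top, and direct sums of stabilised simple AT-algebras in between. Related subquotients were later used to recover number fields from their Bost-Connes algebras \cite{KT}. So the individual layers are well understood. However, the number of layers grows with $F$, and to deduce a regularity property for $\CQ$ itself one needs to know that regularity survives an unlimited number of extensions.

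The usual measure of regularity is the nuclear dimension of Winter and Zacharias. For an ideal $J$ in a $C^*$-algebra $E$, they proved in \cite[Proposition~2.9]{WZ} that
\begin{equation}\label{WZbound}
\max\{\dn J,\dn E/J\}\leq \dn E\leq \dn J+\dn E/J+1.
\end{equation}
It is a well-known question whether the first inequality is always an equality, as it is for commutative algebras (see \cite{BW,STW}). Even the case of the Toeplitz algebra was open until the work of Brake and Winter \cite{BW}. Equality has since been proved for the Cuntz-Toeplitz algebras \cite{Ea}, and for essential extensions of commutative algebras by the compact operators \cite{GT} or by a stable Kirchberg algebra \cite{ENSW}. Evington \cite{Ev} lowered the upper bound by one for full extensions of $\mathcal O_\infty$-stable algebras by stable ideals. All these results restrict both the ideal and the quotient.

Here we prove that for every ideal $J$ in every $C^*$-algebra $E$,
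\[
\dn E\leq\max\{\dn J,\dr E/J\}\quad\text{and}\quad \dn E\leq \dn J+\dn E/J,
\]
where $\dr$ is the decomposition rank of Kirchberg and Winter \cite{KW}. The first inequality answers the question, with no hypothesis on the ideal or the extension, whenever the two dimensions of the quotient agree. They agree for separable commutative, continuous-trace and subhomogeneous algebras, and for the unital stably finite classifiable algebras. The second inequality improves \eqref{WZbound} for all extensions, and answers the question for AF ideals with no hypothesis on the quotient. Together they contain the upper bounds in the five papers just mentioned. We do not settle the question in full: we leave it open, for example, when the quotient is purely infinite and the ideal is not AF.

We fix our notation in \S\ref{prelim}, and prove the two inequalities in \S\ref{extensions}. Since the first one loses nothing at each step, it can be iterated through a transfinite composition series. We do this in \S\ref{series}, and obtain the nuclear dimension of every separable type~I $C^*$-algebra. In \S\ref{BCalgebra} we return to the Hecke algebras. We show that $A_F$ has nuclear dimension exactly $\vert F\vert$, and that $\CQ$ is an extension of a commutative algebra by an ideal which has nuclear dimension one and absorbs the Jiang-Su algebra $\JS$. An Appendix contains the fact about sequences of matrices on which \S\ref{extensions} depends.

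\subsection*{Acknowledgements}
The splitting of an extension by a quasicentral approximate unit comes from \cite{WZ}. The idea of using Lin's theorem on almost commuting matrices to make one colour serve both the ideal and the quotient is due to Brake and Winter \cite{BW}, for whom the ideal is $\K$. Our contribution is to apply it inside the finite-dimensional algebras which approximate an arbitrary ideal. The way in which coarse pieces absorb fine pieces of the same colour imitates the finite union theorem for asymptotic dimension \cite{BD}.

\section{Preliminaries}\label{prelim}

We write c.p.\ for completely positive and c.p.c.\ for completely positive and contractive. A c.p.\ map has \emph{order zero} if it preserves orthogonality of positive elements. By \cite{WZ0}, a c.p.c.\ order zero map $\phi:A\to C$ has the form $\phi(x)=g\pi(x)$. Here $\pi$ is a homomorphism of $A$ into the weak closure of $C^*(\phi(A))$ in $C^{**}$, called the \emph{supporting homomorphism}, and $g$ is a positive contraction commuting with $\pi(A)$; when $A$ is unital, $g=\phi(1)$. Thus
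\begin{equation}\label{ozidentity}
\phi(xy)=\phi(x)\pi(y)\quad\text{and}\quad\phi(xy)\phi(z)=\phi(x)\phi(yz).
\end{equation}
There is an associated homomorphism $C_0((0,1],A)\to C$ which takes the function $r\mapsto rx$ to $\phi(x)$. For $\delta>0$, the formula $(\phi-\delta)_+(x):=(g-\delta)_+\pi(x)$ defines a c.p.c.\ order zero map into $C$ which is within $\delta$ of $\phi$. When $A$ is finite-dimensional, its cone is projective, so every c.p.c.\ order zero map from $A$ into a quotient lifts to a c.p.c.\ order zero map \cite[Remark~2.4]{KW}.

We have $\dn A\leq n$ if, for every finite $X\subset A$ and $\epsilon>0$, there are finite-dimensional algebras $N_0,\dots,N_n$, c.p.c.\ maps $\psi_i:A\to N_i$ and c.p.c.\ order zero maps $\phi_i:N_i\to A$ such that
\[
\big\|x-\textstyle{\sum_{i=0}^n}\phi_i\psi_i(x)\big\|<\epsilon\ \text{ for }x\in X.
\]
The indices $i$ are called \emph{colours}. We have $\dr A\leq n$ if we can also make $\sum_i\phi_i:\bigoplus_iN_i\to A$ contractive. If $\dn A\leq n$, then by \cite[Proposition~3.2]{WZ} there is a net of approximations in which $\|\psi_i(x)\psi_i(y)\|\to0$ for all orthogonal positive $x$ and $y$. Applying \eqref{ozidentity} to the limit of this net shows that in the definition of $\dn A\leq n$ we may also require
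\begin{equation}\label{almostoz}
\|\psi_i(xy)\psi_i(z)-\psi_i(x)\psi_i(yz)\|<\epsilon\ \text{ for }x,y,z\in X.
\end{equation}

We use the following properties from \cite[\S\S3--4]{KW} and \cite[\S2]{WZ}. We always have $\dn A\leq\dr A$. Both invariants are preserved by stable isomorphism, and neither increases on passing to an ideal or a quotient. The value of either on a finite direct sum or an inductive limit is at most the supremum of its values on the terms. For separable algebras, each vanishes exactly on the AF-algebras. For a separable continuous-trace algebra, both equal the covering dimension of the spectrum. In particular, AT-algebras have decomposition rank at most one.

We write $E_\infty$ for $\ell^\infty(E)/c_0(E)$, and view $E$ as the subalgebra of constant sequences. If $J$ is an ideal in $E$, then $J_\infty$ is an ideal in $E_\infty$. Expressions such as $1-h$ are computed in the unitisation. A sequence of c.p.c.\ maps induces a c.p.c.\ map of sequence algebras, which has order zero if all the terms do.

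We call a map $\Theta:E\to E_\infty$ \emph{one-coloured} if $\Theta(x)$ is the class of $(\phi_k\psi_k(x))_k$, where each $\psi_k$ is a c.p.c.\ map of $E$ into a finite-dimensional algebra, and $\phi_k$ is a c.p.c.\ order zero map of that algebra into $E$. To prove $\dn E\leq n$, it is enough to find, for each finite set $X$ of positive contractions and each $\epsilon>0$, one-coloured maps $\Theta_0,\dots,\Theta_n$ such that $\|x-\sum_i\Theta_i(x)\|<\epsilon$ for $x\in X$. If $N$ is finite-dimensional, $\psi:E\to N$ is c.p.c.\ and $\kappa:N\to E_\infty$ is c.p.c.\ of order zero, then lifting $\kappa$ shows that $\kappa\psi$ is one-coloured.

\section{Extensions}\label{extensions}

This section is devoted to our main result.

\begin{theorem}\label{main}
Let $J$ be an ideal in a $C^*$-algebra $E$. Then
\begin{enumerate}\smallskip
\item[(a)] $\dn E\leq\max\{\dn J,\dr E/J\}$;
\smallskip
\item[(b)] $\dn E\leq\dn J+\dn E/J$.
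\smallskip
\end{enumerate}
\end{theorem}

The proof of \eqref{WZbound} writes $x=(1-h)x+hx$ for a quasicentral $h\in J$, and spends the colours of $E/J$ on the first term and those of $J$ on the second. We want one colour to carry a piece of each term. These two pieces overlap, so we cut the second along a projection. One part can then be added to the order zero map which carries the first piece, and the other part is orthogonal to that map. The ideal need not contain any projections, so we make the cut in the algebras which approximate it.

We first put these approximations in a convenient form.

\begin{lemma}\label{colours}
Suppose that $\dn J\leq n$. Let $M$ be a separable $C^*$-subalgebra of $E_\infty$, and let $B:=M\cap J_\infty$. For $0\leq i\leq n$ and $k\in\N$ there are finite-dimensional algebras $G_{i,k}$, c.p.c.\ maps $\sigma_{i,k}:J\to G_{i,k}$ and c.p.c.\ order zero maps $\theta_{i,k}:G_{i,k}\to J$ for which the induced maps
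\[
\sigma_i:J_\infty\to\G_i:=\textstyle{\prod_k}G_{i,k}/\textstyle{\bigoplus_k}G_{i,k}\quad\text{and}\quad\theta_i:\G_i\to J_\infty
\]
have the following properties:
\begin{enumerate}
\item[(a)] $\sum_i\theta_i\sigma_i(v)=v$ for $v\in B$;
\item[(b)] $\sigma_i\vert_B$ has order zero;
\item[(c)] for $m\in M$, $v\in B$ and $z\in\G_i$, we have
\[
m\,\theta_i(\sigma_i(v)z)=\theta_i(\sigma_i(mv)z)\quad\text{and}\quad
\theta_i(z\sigma_i(v))\,m=\theta_i(z\sigma_i(vm)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Take a dense sequence in $B$, and represent each term by a bounded sequence in $J$. At stage $k$, choose an approximation for $J$ which satisfies \eqref{almostoz}, with $\epsilon=1/k$ and $X$ consisting of the $k$th coordinates of the first $k$ representatives. Then (a) holds, and $\sigma_i(xy)\sigma_i(z)=\sigma_i(x)\sigma_i(yz)$ for $x,y,z\in B$. If $x,z\geq0$ and $xz=0$, this gives $\sigma_i(x)\sigma_i(z)=\sigma_i(x^{1/2})\sigma_i(x^{1/2}z)=0$, which is (b).

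For (c), represent $E_\infty$ faithfully on a Hilbert space $H$, and consider the positive semidefinite form
\[
(v\otimes\xi\mid v'\otimes\xi'):=(\theta_i\sigma_i(v'^*v)\xi\mid\xi')
\]
on the algebraic tensor product of $B$ and $H$. By (a), the sum of these forms over $i$ is $(v\xi\mid v'\xi')$. Since $B$ is an ideal in $M$, we can form the vector $vm\otimes\xi-v\otimes m\xi$. It is null for the sum, and hence for each summand. The Cauchy-Schwarz inequality now gives $\theta_i\sigma_i(v'^*vm)=\theta_i\sigma_i(v'^*v)m$. Products span $B$, so
\[
\theta_i\sigma_i(vm)=\theta_i\sigma_i(v)m\quad\text{and}\quad \theta_i\sigma_i(mv)=m\,\theta_i\sigma_i(v)
\]
for all $v\in B$, the second equation being the adjoint of the first. If $\rho$ is the supporting homomorphism of $\theta_i$, then multiplying the second equation on the right by $\rho(z)$, and the first on the left, gives (c).
\end{proof}

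The next proposition is the main step. It combines an order zero map $\alpha$, which will come from the quotient, with one colour from the ideal.

\begin{prop}\label{merge}
Let $M$ and $B$ be as in Lemma~\ref{colours}, and let $(\G,\sigma,\theta)$ be one of the triples $(\G_i,\sigma_i,\theta_i)$. Let $N$ be a finite-dimensional $C^*$-algebra, $\psi:E\to N$ a c.p.c.\ map, and $\pi:N\to(E_\infty)^{**}$ a homomorphism. Suppose that $a\in M$ and $b,c\in B$ are positive elements such that
\begin{enumerate}
\item[(i)] $a$ and $b$ commute with each other and with $\pi(N)$, and $a\pi(1)=a$, $b\pi(1)=b$;
\item[(ii)] $\alpha(y):=a\pi(y)\in M$ and $\beta(y):=b\pi(y)\in B$ for all $y\in N$;
\item[(iii)] $ac=0$, $\|a+b\|\leq1$ and $\|b+c\|\leq1$.
\end{enumerate}
Define $T:E\to J_\infty$ by $T(x):=\beta\psi(x)+c^{1/2}xc^{1/2}$. Then $\theta\sigma T$ is one-coloured, and for every $\epsilon>0$ there is a one-coloured map $\Theta$ such that
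\[
\|\Theta(x)-\alpha\psi(x)-\theta\sigma T(x)\|\leq\epsilon\ \text{ for every positive contraction $x\in E$.}
\]
\end{prop}

\begin{proof}
We drop the index $i$ from $G_{i,k}$, $\sigma_{i,k}$ and $\theta_{i,k}$. Lift $\beta$ to c.p.c.\ order zero maps $\beta_k:N\to J$, and $c$ to positive elements $c_k\in J$. The c.p.\ maps $T_k(x):=\beta_k\psi(x)+c_k^{1/2}xc_k^{1/2}$ induce $T$, and $\|T_k\|\leq\|\beta_k(1)+c_k\|$. By (iii), we can rescale them to be contractive without changing $T$. Thus $\theta\sigma T$ is one-coloured.

Now fix $\delta\in(0,1)$, and put $\chi(t):=\min\{t/\delta,1\}$ and $a':=(a-\delta)_+$.

\smallskip
\emph{Step 1: the cut.} Let $\Omega:=[0,1]\times(0,1]$, with coordinate functions $s$ and $t$. Each $w\in C_0(\Omega)$ is a uniform limit of polynomials divisible by $t$. So by (ii), the function $r\mapsto w(a,rb)\pi(y)$ belongs to $C_0((0,1],B)$ for each $y\in N$. Applying the homomorphism associated to the order zero map $\sigma\vert_B$ gives a homomorphism $\Psi:C_0(\Omega)\otimes N\to\G$ such that
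\begin{equation}\label{Psi}
\Psi(f(s)t\otimes y)=\sigma(f(a)\beta(y))\ \text{ for }f\in C[0,1]\text{ and }y\in N.
\end{equation}
Let $R:=[\delta,1]\times[\delta,1]$. Proposition~\ref{cut} provides a projection $p\in\G$ which commutes with the range of $\Psi$ and satisfies
\begin{align}
p\,\Psi(w\otimes y)&=0&&\text{if $w=0$ on $R$,}\label{p1}\\
(1-p)\Psi(w\otimes y)&=0&&\text{if $w=0$ on $\Omega\setminus R$,}\label{p2}\\
p\,\Psi(w\otimes 1)&=p&&\text{if $w=1$ on $R$.}\label{p3}
\end{align}
In particular, $p$ commutes with $\sigma\beta(N)$.

\smallskip
\emph{Step 2: the part under $p$.} We claim that
\[
\alpha'(y):=a'\pi(y)+\theta(p\,\sigma\beta(y))
\]
defines a c.p.c.\ order zero map $\alpha':N\to E_\infty$. Let $e:=\theta(p\,\sigma(b))$. Then $0\leq e\leq\theta\sigma(b)\leq b$ by Lemma~\ref{colours}(a). For $y\in N$, the element $m_y:=\chi(a)\pi(y)$ belongs to $M$. The function $(1-\chi(s))t$ vanishes on $R$, so Lemma~\ref{colours}(c), \eqref{Psi} and \eqref{p1} give
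\[
m_ye=\theta\big(\sigma(\chi(a)\beta(y))p\big)=\theta\big(\Psi(\chi(s)t\otimes y)p\big)=\theta(p\,\sigma\beta(y)).
\]
The same calculation on the other side shows that $em_y=\theta(p\,\sigma\beta(y))$. Taking $y=1$ gives $\chi(a)e=e=e\chi(a)$, and hence
\[
\pi(y)e=m_ye=\theta(p\,\sigma\beta(y))=em_y=e\pi(y).
\]
Thus $\alpha'(y)=(a'+e)\pi(y)$, where $a'+e$ is positive and commutes with $\pi(N)$. Since $a'+e\leq a+b\leq1$, the claim follows.

\smallskip
\emph{Step 3: the remaining part.} Consider the positive element
\[
d:=(1-p)\Psi((t-\delta)_+\otimes1)+\sigma(c)
\]
of $\G$. We show that
\begin{equation}\label{dorth}
pd=0\quad\text{and}\quad a'\theta(dz)=0\ \text{ for all }z\in\G.
\end{equation}
Choose $w\in C_0(\Omega)$ with $wst=1$ on $R$. By \eqref{p3} and \eqref{Psi}, $p=p\,\Psi(w\otimes1)\sigma(ab)$. The positive elements $ab$ and $c$ of $B$ are orthogonal, so $\sigma(ab)\sigma(c)=0$. Hence $p\,\sigma(c)=0$, and $pd=0$. Next, let $w':=(t-\delta)_+/t\in C_0(\Omega)$, so that $d=\sigma(b)\Psi(w'\otimes1)(1-p)+\sigma(c)$. Lemma~\ref{colours}(c) gives
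\[
a'\theta(dz)=\theta\big(\sigma(a'b)\Psi(w'\otimes1)(1-p)z+\sigma(a'c)z\big).
\]
Here $a'c=0$ by (iii). We also have $\sigma(a'b)\Psi(w'\otimes1)=\Psi((s-\delta)_+(t-\delta)_+\otimes1)$, which is annihilated by $1-p$ because of \eqref{p2}. This proves \eqref{dorth}.

Represent $d$ by a bounded sequence of positive elements $d_k\in G_k$. Let $q_k$ be the spectral projection of $d_k$ for $[\delta,\infty)$, and let $q\in\G$ be the class of $(q_k)$. Then $q\in d\G$ and $\|(1-q)d\|\leq\delta$. From \eqref{dorth} we get $pq=0$ and $a'\theta(q)=0$. Since $\theta$ has order zero, $pq=0$ implies that $e\theta(q)=0$. Therefore
\begin{equation}\label{orth}
\alpha'(1)\theta(q)=0.
\end{equation}

\smallskip
\emph{Step 4: the error.} Let $x\in E$ be a positive contraction, and put
\[
z:=\sigma T(x)-p\,\sigma\beta\psi(x)=(1-p)\sigma\beta\psi(x)+\sigma(c^{1/2}xc^{1/2}).
\]
Then $z$ is a positive contraction, and $z\leq(1-p)\sigma(b)+\sigma(c)\leq d+\delta$. Hence
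\[
\|(1-q)z\|^2\leq\|(1-q)z(1-q)\|\leq2\delta,
\]
and so $\|z-qzq\|\leq2\sqrt{2\delta}$. Since $qp=0$, we have $qzq=q\,\sigma T(x)q$. Since $\|a-a'\|\leq\delta$, it follows that
\begin{equation}\label{error}
\big\|\alpha\psi(x)+\theta\sigma T(x)-\alpha'\psi(x)-\theta(q\,\sigma T(x)q)\big\|\leq\delta+2\sqrt{2\delta}.
\end{equation}

\smallskip
\emph{Step 5: lifting.} Let $\theta_k':=(\theta_k\vert_{q_kG_kq_k}-\delta)_+$, and let $E_k$ be the $C^*$-subalgebra
\[
E_k:=\{x\in E\mid x\theta_k'(q_k)=\theta_k'(q_k)x=0\}.
\]
With $f_k:=\chi(\theta_k(q_k))$, we have $(1-f_k)E(1-f_k)\subset E_k$. The class of $(f_k)$ is $f:=\chi(\theta(q))$, and \eqref{orth} implies that $\alpha'(y)=(1-f)\alpha'(y)(1-f)$ for $y\in N$. So $\alpha'$ takes values in the image of $\prod_kE_k$ in $E_\infty$, and we can lift it to c.p.c.\ order zero maps $\alpha_k':N\to E_k$. The ranges of $\alpha_k'$ and $\theta_k'$ are orthogonal, so their sum is a c.p.c.\ order zero map of $N\oplus q_kG_kq_k$ into $E$. We compose it with the c.p.c.\ map
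\[
x\mapsto\big(\psi(x),\,q_k\sigma_kT_k(x)q_k\big).
\]
These compositions induce a one-coloured map $\Theta$. By \eqref{error}, $\Theta$ is within $2\delta+2\sqrt{2\delta}$ of $\alpha\psi+\theta\sigma T$ on positive contractions, and it only remains to take $\delta$ small.
\end{proof}

The decomposition rank enters the proof of Theorem~\ref{main} only through the next lemma, which is essentially \cite[Lemma~3.6]{KW}.

\begin{lemma}\label{sharp}
Suppose that $\dr D\leq n$, that $X\subset D$ is a finite set of positive contractions, and that $\eta>0$. Then there are finite-dimensional algebras $N_0,\dots,N_n$, c.p.c.\ maps $\psi_i:D\to N_i$ and c.p.c.\ order zero maps $\phi_i:N_i\to D$ such that, for $x\in X$ and each $i$,
\[
\big\|x-\textstyle{\sum_j}\phi_j\psi_j(x)\big\|\leq\eta\quad\text{and}\quad\|x\phi_i(1)-\phi_i\psi_i(x)\|\leq\eta.
\]
\end{lemma}

\begin{proof}
Take an approximation in which $\phi=\sum\phi_i$ is contractive, and which is accurate to within $\lambda$ on $x$ and $x^2$ for $x\in X$. Write $\psi=(\psi_i)$ and $y=\psi(x)$. The Schwarz inequality gives $\phi(y)^2\leq\phi(y^2)\leq\phi\psi(x^2)$, so $\|\phi(y^2)-\phi(y)^2\|\leq3\lambda$. By Stinespring's theorem, $\phi=V^*\rho(\cdot)V$ for a representation $\rho$ and a contraction $V$. For every contraction $y'$, the element
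\[
\phi(yy')-\phi(y)\phi(y')=V^*\rho(y)(1-VV^*)\rho(y')V
\]
therefore has norm at most $\sqrt{3\lambda}$. When $y'$ is the identity of $N_i$, this gives $\|\phi_i\psi_i(x)-x\phi_i(1)\|\leq\sqrt{3\lambda}+\lambda$. Now take $\lambda$ small.
\end{proof}

Both parts of Theorem~\ref{main} start from the same construction. Suppose that $X\subset E$ is a finite set of positive contractions, and that we have chosen an approximation $(N_i,\psi_i,\phi_i)$ for $E/J$. We view the $\psi_i$ as maps on $E$. We lift each $\phi_i$ to a c.p.c.\ order zero map into $E$, which we still call $\phi_i$, and we denote its supporting homomorphism by $\pi_i$. Let $E_0$ be the separable $C^*$-algebra generated by $X$ and the $\phi_i(N_i)$. An approximate unit for $E_0\cap J$ which is quasicentral in $E_0$ determines a positive contraction $h\in J_\infty$. This element commutes with $E_0$, and hence with each $\pi_i(N_i)$, and it satisfies $(1-h)(E_0\cap J)=0$. Thus
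\begin{equation}\label{atinfinity}
\|w(h)x\|\leq\|w\|_\infty\|x+J\|\ \text{ for $x\in E_0$ and $w\in C[0,1]$ with $w(1)=0$.}
\end{equation}
With $n\geq\dn J$, we apply Lemma~\ref{colours} to $M:=C^*(E_0,h)$ to get maps $\sigma_i$ and $\theta_i$ for $0\leq i\leq n$.

\begin{proof}[Proof of Theorem~\ref{main}(a)]
We may assume that $n:=\max\{\dn J,\dr E/J\}$ is finite. Fix $X$ and $\delta\in(0,1)$, and put $\chi(t):=\min\{t/\delta,1\}$ and $\omega:=(1-\chi)^{1/2}$. By approximating $\omega$ with polynomials, we can choose $\eta\in(0,\delta^2/2]$ such that $\|[x,\omega(u)]\|\leq\delta/2$ whenever $x$ and $u$ are positive contractions with $\|[x,u]\|\leq2\eta$. We carry out the above construction with an approximation for $E/J$ given by Lemma~\ref{sharp}.

Let $u_i:=(1-h)\phi_i(1)$. By \eqref{atinfinity}, for $x\in X$ we have
\begin{equation}\label{outer}
\big\|(1-h)x-\textstyle{\sum_i}u_i\pi_i\psi_i(x)\big\|\leq\eta\quad\text{and}\quad\|xu_i-\pi_i(\psi_i(x))u_i\|\leq\eta.
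\end{equation}
Since $\pi_i(\psi_i(x))u_i$ is self-adjoint, the second estimate implies that $\|[x,u_i]\|\leq2\eta$. Since $\chi(t)/t$ extends to a continuous function on $[0,1]$ bounded by $1/\delta$, it also implies that
\begin{equation}\label{collar}
\|x\chi(u_i)-\pi_i(\psi_i(x))\chi(u_i)\|\leq\eta/\delta\leq\delta/2.
\end{equation}
Now define
\[
a_i:=(u_i-\delta)_+,\qquad b_i:=h\chi(u_i),\qquad c_i:=h(1-\chi(u_i)).
\]
Together with $\pi_i$, these satisfy conditions (i) and (ii) of Proposition~\ref{merge}. They satisfy (iii) because $\chi=1$ on $[\delta,1]$, $a_i+b_i\leq(1-h)+h=1$, and $b_i+c_i=h$. Let $\alpha_i$ and $T_i$ be the corresponding maps. For $x\in X$ we have
\[
T_i(x)-hx=h\big(\pi_i(\psi_i(x))-x\big)\chi(u_i)+h[\omega(u_i),x]\omega(u_i),
\]
so $\|T_i(x)-hx\|\leq\delta$ by \eqref{collar} and our choice of $\eta$.

Applying Proposition~\ref{merge} to the pair $(\sigma_i,\theta_i)$ gives a one-coloured map $\Theta_i$ which is within $\delta$ of $\alpha_i\psi_i+\theta_i\sigma_iT_i$ on $X$. Since $\|a_i-u_i\|\leq\delta$, we get
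\[
\|\Theta_i(x)-u_i\pi_i\psi_i(x)-\theta_i\sigma_i(hx)\|\leq3\delta\ \text{ for }x\in X.
\]
The element $hx$ belongs to $B$, so $\sum_i\theta_i\sigma_i(hx)=hx$. Summing over $i$ and using \eqref{outer} gives $\|x-\sum_{i=0}^n\Theta_i(x)\|\leq(3n+4)\delta$. Since $\delta$ was arbitrary, $\dn E\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
We may assume that $n:=\dn J$ and $l:=\dn E/J$ are finite. Fix $X$ and $\delta>0$. We carry out the construction with an approximation $(N_j,\psi_j,\phi_j)_{j=0}^l$ for $E/J$ which is accurate to within $\delta$ on the image of $X$. Define functions on $[0,1]$ by
\[
w_0(t):=(1-2t)_+,\qquad w_2(t):=(2t-1)_+,\qquad w_1:=1-w_0-w_2,
\]
and put
\[
a:=w_0(h)\phi_0(1),\qquad b:=w_1(h)\phi_0(1),\qquad c:=w_2(h).
\]
Since $w_1(0)=w_2(0)=0$ and $w_0w_2=0$, these elements and $\pi_0$ satisfy the hypotheses of Proposition~\ref{merge}. Let $\alpha$ and $T$ be the corresponding maps, with $\psi=\psi_0$. For $1\leq j\leq l$, let $\kappa_j$ be the c.p.c.\ order zero map $(1-w_2(h))\phi_j$. For $x\in X$ we have
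\[
\alpha\psi_0(x)+T(x)+\sum_{j=1}^l\kappa_j\psi_j(x)=(1-w_2(h))\sum_{j=0}^l\phi_j\psi_j(x)+w_2(h)x,
\]
and by \eqref{atinfinity} this is within $\delta$ of $x$. Since $T(x)\in B$, the left-hand side equals
\[
\big(\alpha\psi_0(x)+\theta_0\sigma_0T(x)\big)+\sum_{i=1}^n\theta_i\sigma_iT(x)+\sum_{j=1}^l\kappa_j\psi_j(x).
\]
By Proposition~\ref{merge}, the maps $\theta_i\sigma_iT$ are one-coloured, and the term in brackets can be approximated on $X$ by a single one-coloured map. The $\kappa_j\psi_j$ are also one-coloured. We have used $1+n+l$ colours, so $\dn E\leq n+l$.
\end{proof}

Both parts of Theorem~\ref{main} are now proved.

\section{The nuclear dimension of a composition series}\label{series}

\subsection{When there are two layers}
Combining Theorem~\ref{main} with the lower bound in \eqref{WZbound} gives the following.

\begin{cor}\label{maxformula}
Let $J$ be an ideal in a $C^*$-algebra $E$, and suppose that either $\dr E/J=\dn E/J$ or $\dn J=0$. Then
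\[
\dn E=\max\{\dn J,\dn E/J\}.
\]
\end{cor}

The equation $\dr D=\dn D$ holds for separable continuous-trace algebras $D$. It holds for separable subhomogeneous algebras, because their decomposition rank is the largest dimension of the spectrum of a homogeneous subquotient \cite{Wi}. It also holds for all separable $D$ with $\dr D\leq1$, because both invariants vanish exactly on the AF-algebras. This last case includes the AT-algebras. By \cite{CETWW} and \cite{TWW}, it includes every finite, unital, simple, separable, nuclear, $\JS$-stable algebra which satisfies the universal coefficient theorem.

\begin{remark}
Taking $E/J$ to be commutative recovers the calculations in \cite{BW}, \cite{GT} and \cite{ENSW}. Separable nuclear $\mathcal O_\infty$-stable algebras have nuclear dimension at most one \cite{BGSW}, so Theorem~\ref{main}(b) recovers the bounds in \cite{Ea} and \cite{Ev}, with no assumption of stability or fullness.
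\end{remark}

\subsection{When there are many layers}
A \emph{composition series} for $A$ is an increasing family of ideals $\{I_\lambda\mid0\leq\lambda\leq\mu\}$, indexed by ordinals, such that $I_0=0$, $I_\mu=A$, and $I_\lambda=\overline{\bigcup_{\nu<\lambda}I_\nu}$ for every limit ordinal $\lambda$. The next estimate does not depend on the length of the series.

\begin{theorem}\label{compseries}
If $\{I_\lambda\}$ is a composition series for a $C^*$-algebra $A$, then
\[
\sup_\lambda\,\dn I_{\lambda+1}/I_\lambda\leq\dn A\leq\sup_\lambda\,\dr I_{\lambda+1}/I_\lambda.
\]
\end{theorem}

\begin{proof}
The first inequality holds because nuclear dimension does not increase on passing to subquotients. For the second, suppose that the supremum $n$ is finite. We have $\dn I_\lambda\leq n$ for all $\lambda$ by transfinite induction, using Theorem~\ref{main}(a) at successor ordinals and the estimate for inductive limits at limit ordinals.
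\end{proof}

Every type~I $C^*$-algebra has a composition series whose subquotients have continuous trace \cite[Theorem~4.5.5]{Di}. For separable algebras, the two bounds in Theorem~\ref{compseries} then coincide.

\begin{cor}\label{typeI}
Let $A$ be a separable type~I $C^*$-algebra. Choose any composition series whose subquotients $I_{\lambda+1}/I_\lambda$ have continuous trace, and let $Y_\lambda$ be their spectra. Then $\dn A=\sup_\lambda\dim Y_\lambda$.
\end{cor}

Thus, for separable type~I algebras, nuclear dimension is the topological dimension studied by Brown and Pedersen \cite{BP}.

\begin{remark}
The $k$th tensor power of the Toeplitz algebra has a composition series which ends with $C(\T^k)$, and whose other layers are direct sums of algebras $C(\T^j)\otimes\K$ with $j<k$. So it has nuclear dimension $k$. The $C^*$-algebra of the three-dimensional real Heisenberg group is an extension of $C_0(\R^2)$ by $C_0(\R\setminus\{0\})\otimes\K$, so it has nuclear dimension two. The Toeplitz algebra also shows that we cannot replace $\dn A$ by $\dr A$ in Theorem~\ref{compseries}: it contains a proper isometry, whereas algebras of finite decomposition rank are quasidiagonal \cite{KW}.
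\end{remark}

\section{The Bost-Connes algebra}\label{BCalgebra}

Let $\PP$ be the set of all primes, and for $F\subset\PP$ let $\Z_F:=\prod_{p\in F}\Z_p$, with group of units $\U(\Z_F)$. By \cite{LR2}, $\CQ$ is the semigroup crossed product $C(\Z_\PP)\rtimes\N^*$, in which $n$ sends $f$ to the function equal to $f(x/n)$ on $n\Z_\PP$ and zero elsewhere. For finite nonempty $F$, let $A_F:=C(\Z_F)\rtimes\N^F$. These algebras form a directed family of subalgebras of $\CQ$ with dense union \cite[\S1]{BLPR}. Evaluation at $0$ induces surjections
\[
A_F\to C^*(\Z^F)=C(\T^F)\quad\text{and}\quad\CQ\to C^*(\Q_+^*)=C(\T^\PP),
\]
whose kernels we denote by $J_F$ and $J_\PP$.

Repeated use of \eqref{WZbound} gives $\dn A_F\leq3\vert F\vert-1$ and $\dn J_F\leq2\vert F\vert-2$, and neither estimate says anything in the limit. We can now find the nuclear dimension of each $A_F$ and of every ideal in $\CQ$.

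\begin{theorem}\label{hecke}
Let $F$ be a finite nonempty set of primes, and let $I$ be a nonzero ideal in $\CQ$.
\begin{enumerate}\smallskip
\item[(a)] We have $\dn J_F\leq1$ and $\dn A_F=\vert F\vert$.
\smallskip
\item[(b)] If $I\subset J_\PP$, then $\dn I=1$ and $I\cong I\otimes\JS$.
\smallskip
\item[(c)] If $I\not\subset J_\PP$, then $\dn I=\infty$ and $I\not\cong I\otimes\JS$.
\smallskip
\end{enumerate}
\end{theorem}

Theorem~2.1 of \cite{BLPR} gives ideals $I_1\subset\dots\subset I_{\vert F\vert}=J_F$ such that $I_1\cong C(\U(\Z_F))\otimes\K$, and each $I_{k+1}/I_k$ is a finite direct sum of stabilised AT-algebras. Since $\U(\Z_F)$ is totally disconnected, $I_1$ is AF. So all these layers have decomposition rank at most one, and Theorem~\ref{compseries} gives $\dn J_F\leq1$. Since $A_F/J_F\cong C(\T^F)$, Corollary~\ref{maxformula} then gives $\dn A_F=\vert F\vert$. This proves (a).

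If $I\not\subset J_\PP$, then $I$ has a quotient $C_0(V)$ for some nonempty open subset $V$ of $\T^\PP$. The set $V$ contains cubes of every dimension, so $\dn I=\infty$. Also, $I$ has a character and $I\otimes\JS$ does not. This proves (c).

For (b) we need some information about the ideal structure of $J_\PP$.

\begin{lemma}\label{ideals}
The space $\Prim J_\PP$ has a basis of compact open sets. No nonzero subquotient of $J_\PP$ is AF or purely infinite.
\end{lemma}

\begin{proof}
By \cite{LR3} (see also \cite[\S4]{BLPR}), $\Prim J_\PP$ is parametrised by the proper subsets $S$ of $\PP$, and has a basis consisting of the sets
\[
U_G:=\{S\mid S\cap G=\emptyset\}
\]
for finite nonempty $G\subset\PP$. If $U_{G'}$ contains the point $\PP\setminus G$, then $G'\subset G$ and $U_G\subset U_{G'}$. So every neighbourhood of $\PP\setminus G$ contains $U_G$. It follows that $U_G$ is compact, and that $\PP\setminus G$ lies in the closure of each point of $U_G$. Hence every nonempty locally closed subset of $\Prim J_\PP$ contains a point of the form $\PP\setminus G$.

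This point is itself locally closed, and \cite[Theorem~4.1]{BLPR} identifies the corresponding simple subquotient with $D_G\otimes\K$, where
\[
D_G:=C(\U(\Z_G))\rtimes\Z^{\PP\setminus G},
\]
and the free abelian group $\Z^{\PP\setminus G}$ on the primes outside $G$ acts by multiplication. Haar measure gives a tracial state on $D_G$, so $D_G$ is not purely infinite. By splitting off one prime, we can write $D_G=D'\rtimes\Z$, where $D'$ is unital and also has a tracial state. In the Pimsner-Voiculescu sequence, the class of the implementing unitary maps to $\pm[1]\in K_0(D')$, which is nonzero. Thus $K_1(D_G)\neq0$, and $D_G$ is not AF. Both properties pass to subquotients and corners, so the result follows.
\end{proof}

The surjection $\CQ\to C^*(\Q_+^*)$ restricts to the surjection of $A_F$ onto the subalgebra $C^*(\Z^F)$, so $J_\PP\cap A_F=J_F$. An ideal in a closed directed union of subalgebras is the closed union of its intersections with them, and hence $J_\PP=\overline{\bigcup_FJ_F}$. The bound on $\dn J_F$ in (a) is independent of $F$, so $\dn J_\PP\leq1$.

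Now let $I\subset J_\PP$ be a nonzero ideal. Then $\dn I\leq1$, and we have equality because $I$ is not AF, by Lemma~\ref{ideals}. Robert and Tikuisis \cite{RT} proved that a separable $C^*$-algebra of finite nuclear dimension is $\JS$-stable if it has no nonzero elementary or purely infinite subquotients and its primitive ideal space has a basis of compact open sets. Elementary algebras are AF, and $\Prim I$ is open in $\Prim J_\PP$, so Lemma~\ref{ideals} shows that $I$ satisfies these hypotheses. Thus $I\cong I\otimes\JS$.

This establishes (b), and with it Theorem~\ref{hecke}.

\appendix
\section{Spectral projections in sequences of matrices}

Lin's theorem \cite{Lin,FR} says that for every $\epsilon>0$ there is a $\delta>0$, independent of the size of the matrix, such that every contractive matrix $x$ with $\|xx^*-x^*x\|<\delta$ is within $\epsilon$ of a normal matrix. We can apply it in each summand of a finite-dimensional algebra. Hence, if the $L_k$ are finite-dimensional $C^*$-algebras, every normal element of $\prod L_k/\bigoplus L_k$ is represented by a bounded sequence of normal elements. We need the following consequence, in which $\Omega=[0,1]\times(0,1]$ again has coordinates $s$ and $t$.

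\begin{prop}\label{cut}
Let $N$ and $G_k$ be finite-dimensional $C^*$-algebras, and let $\G:=\prod G_k/\bigoplus G_k$. Suppose that $\Psi:C_0(\Omega)\otimes N\to\G$ is a homomorphism and that $R\subset\Omega$ is compact. Then there is a projection $p\in\G$ which commutes with the range of $\Psi$ and satisfies \eqref{p1}, \eqref{p2} and \eqref{p3} for $w\in C_0(\Omega)$ and $y\in N$.
\end{prop}

\begin{proof}
Lift the order zero map $y\mapsto\Psi(t\otimes y)$ to c.p.c.\ order zero maps $N\to G_k$. Since $G_k$ is finite-dimensional, their supporting homomorphisms $\rho_k$ take values in $G_k$. They induce a homomorphism $\rho:N\to\G$ such that
\begin{equation}\label{tensor}
\Psi(w\otimes y)=\Psi(w\otimes1)\rho(y)=\rho(y)\Psi(w\otimes1)
\end{equation}
for $w=t$. Both equations then hold for $w\in tC_0(\Omega)$, and by density for all $w\in C_0(\Omega)$.

The function $\zeta:=t(1+is)$ is a homeomorphism of $\Omega$ onto $\Delta\setminus\{0\}$, where $\Delta\subset\C$ is the closed triangle with vertices $0$, $1$ and $1+i$. We use it to view $R$ as a subset of $\Delta\setminus\{0\}$, and $C_0(\Omega)$ as the functions in $C(\Delta)$ which vanish at $0$. Then $Z:=\Psi(\zeta\otimes1)$ is normal with spectrum in $\Delta$, and $\Psi(w\otimes1)=w(Z)$.

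Let $L_k$ be the commutant of $\rho_k(N)$ in $\rho_k(1)G_k\rho_k(1)$. By \eqref{tensor}, $\rho(u)Z\rho(u)^*=Z$ for every unitary $u\in N$. So if $(Z_k')$ represents $Z$, then so does the sequence of averages
\[
\int\rho_k(u)Z_k'\rho_k(u)^*\,du\in L_k
\]
over the unitary group of $N$. By Lin's theorem, $Z$ is represented by a bounded sequence of normal elements $Z_k\in L_k$. After applying a continuous retraction of $\C$ onto $\Delta$, we may suppose that each $Z_k$ has spectrum in $\Delta$.

Let $p_k\in L_k$ be the spectral projection of $Z_k$ for $R$, and let $p$ be the class of $(p_k)$. By \eqref{tensor}, $\Psi(w\otimes y)$ is represented by the sequence $w(Z_k)\rho_k(y)$, whose terms commute with the $p_k$. We have $p_kw(Z_k)=0$ if $w=0$ on $R$, $(1-p_k)w(Z_k)=0$ if $w=0$ off $R$, and $p_kw(Z_k)=p_k$ if $w=1$ on $R$. These give the three required relations.
\end{proof}

\end{document}
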